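\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{tikz}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\m}{\mathfrak m}
\newcommand{\cl}{\mathrm c}
\newcommand{\op}{\mathrm o}
\newcommand{\Min}{M^{\mathrm{in}}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Sh}{Sh}

\title{Viterbo functors which are not localizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

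\begin{document}

\begin{abstract}
Sylvan proved that the Viterbo functor from a Weinstein domain to a subdomain which is itself Weinstein is a homological epimorphism, and asked whether it is always a localization. We show that the answer is no in every dimension $2n\ge4$, even when the subdomain is a neighborhood of a closed exact Lagrangian. The obstruction is a deformation of the Lagrangian's Yoneda module over a noncommutative local ring.

It follows that the regular Lagrangian conjecture is false in the same dimensions. We also obtain an exact Lagrangian filling in the standard four-ball which is neither regular nor decomposable.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the \emph{Viterbo functor}, which restricts the wrapped Fukaya category of a Liouville domain to that of a subdomain. We decide whether it must be a localization when both domains are Weinstein, and we use the answer to find exact Lagrangians which cannot be placed in a Weinstein skeleton. As is customary in this setting, a Liouville domain or cobordism counts as Weinstein if it is Liouville homotopic to a Weinstein one.

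\subsection{The Viterbo map}
Let $\Min\subset M$ be a Liouville subdomain, with $M$ and $\Min$ both Weinstein. Two general facts are known about
\[
\V\colon\W(M)\to\Perf\W(\Min).
\]
If the cobordism $M\setminus\Min$ is also Weinstein, then $\V$ is a localization, by a theorem of Ganatra, Pardon, and Shende \cite[Proposition 11.2]{GPS2}. With no hypothesis on the cobordism, Sylvan proved that $\V$ is a homological epimorphism, so that the induced functor $\V_!$ on module categories is a localization \cite[Theorem 1.8]{Syl}. The two conclusions differ by whether $\ker\V_!$ is generated by perfect modules \cite{Nee}.

Sylvan asked whether the stronger conclusion always holds, up to summands \cite[Question 1.7]{Syl}. He expected that it does not, and he singled out the case where $\Min$ is a neighborhood of a closed exact Lagrangian as a weak form of the regular Lagrangian conjecture. We show that it fails already in that case.

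\begin{thm}\label{thm:main}
There is a four-dimensional Weinstein domain $M$, containing a closed, oriented, exact Lagrangian surface $L$ of genus two, with the following property. For every closed connected manifold $Z$, possibly a point, and over every field, the Viterbo functor
\[
\V\colon\W(M\times T^*Z)\to\Perf\W\bigl(T^*(L\times Z)\bigr)
\]
to a Weinstein neighborhood of $L\times Z$ is not a localization, even up to summands.
\end{thm}

The categories here are $\Z$-graded. The domain $M$ is explicit: it is obtained from the cotangent bundle of a closed surface by attaching six Weinstein $2$-handles along conormal lifts of simple closed curves. The range of dimensions is optimal, because every two-dimensional Liouville cobordism is Weinstein. Combining Theorem \ref{thm:main} with Sylvan's theorem, we see that $\ker\V_!$ is not compactly generated. In particular, no collection of Lagrangian disks generates it.

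The algebraic model for the example is the map
\[
\kk\langle u^{\pm1},x\rangle/(uxu^{-1}-x^2)\to\kk[u^{\pm1}],\qquad x\mapsto0.
\]
The relation places $x$ in every power of the ideal it generates, so no infinitesimal deformation can leave the locus $x=0$. However, there is a local ring in which the relation has a solution with $x$ a nonzero element of the maximal ideal. By Nakayama's lemma, this could not happen if the locus $x=0$ were cut out by the vanishing of perfect complexes. This use of Nakayama's lemma comes from Keller's counterexample to the telescope conjecture \cite{Kel}. Our main task is to realize the equation $uxu^{-1}=x^2$ near an \emph{embedded} Lagrangian.

\subsection{Regular Lagrangians}
An exact Lagrangian in a Weinstein domain, closed or with Legendrian boundary, is \emph{regular} if the Weinstein structure can be homotoped, keeping the submanifold exact Lagrangian, until the Liouville vector field is tangent to it. Eliashberg, Ganatra, and Lazarev introduced this notion and asked whether every exact Lagrangian in a Weinstein domain is regular \cite[Problem 2.5]{EGL}. The affirmative answer is known as the regular Lagrangian conjecture.

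Earlier non-regular examples have nonempty negative ends. They include the caps of Eliashberg--Murphy \cite{EM} and Lin \cite{Lin} and the concordances of Dimitroglou Rizell--Golovko \cite{DG1,DG2}, all of which are detected by smooth topology. On the positive side, Breen, Roy, and Wang recently proved that Lagrangian disks in four-dimensional Weinstein domains are regular up to Weinstein deformation equivalence. They record the case of general fillings as open \cite[Theorem A and Question 1.3]{BRW}.

\begin{cor}\label{cor:regular}
The closed exact Lagrangian $L\times Z\subset M\times T^*Z$ is not regular, and the complement of its Weinstein neighborhood is a Liouville cobordism which is not Weinstein. Thus the regular Lagrangian conjecture fails in every dimension $2n\ge4$.
\end{cor}

The example can be moved into the standard ball. There it also shows that not every filling is decomposable, that is, built from the elementary cobordisms of \cite{EHK}.

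\begin{thm}\label{thm:ball}
There is a six-component Legendrian link in the standard contact $S^3$ with a connected, oriented, exact Lagrangian filling in the standard four-ball which is not regular, and hence not decomposable. The filling has genus two and vanishing Maslov class.
\end{thm}

We do not claim that this link has no other filling which is regular. Our construction also depends on the fundamental group of $L$, and it leaves open the cases of tori and of simply connected Lagrangians.

\subsection{Outline of the paper}
Section \ref{sec:algebra} gives a criterion, in terms of deformations over local rings, for a Viterbo functor not to be a localization. Section \ref{sec:geometry} constructs $M$ and $L$ from an immersion of one surface into another.

In Section \ref{sec:sheaves} we describe the Yoneda module of $L$ by a constructible sheaf and deform that sheaf by regluing it along a figure eight. The three results above are proved at the end of that section.

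\section{Localizations and deformations}\label{sec:algebra}

\subsection{Algebraic preliminaries}
Fix a field $\kk$. All categories are $\kk$-linear $A_\infty$-categories, and functors are extended to $\Perf$ without change of notation. For $F\colon\A\to\B$, let $\ker F\subset\Perf\A$ be the full subcategory of objects sent to zero. We call $F$ a \emph{localization} if
\[
\Perf\bigl((\Perf\A)/\ker F\bigr)\to\Perf\B
\]
is a quasi-equivalence.

\begin{defn}
A \emph{local algebra} is a $\kk$-algebra $R$, not necessarily commutative, with a $\kk$-algebra map $R\to\kk$ such that every element outside its kernel $\m$ is invertible. Modules over $R$ are right modules. A \emph{deformation} over $R$ of a functor $P\colon\A\to\Perf\kk$ is a functor $\PP\colon\A\to\Perf R$ with $\PP\otimes^{\mathbb L}_R\kk\cong P$.
\end{defn}

\begin{lemma}\label{lem:nakayama}
Let $F\colon\A\to\B$ be a localization, and suppose $P\colon\A\to\Perf\kk$ vanishes on $\ker F$. Then every deformation $\PP$ of $P$ factors through $F$.
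\end{lemma}
\begin{proof}
For $X\in\ker F$, the perfect complex $\PP(X)$ satisfies $\PP(X)\otimes^{\mathbb L}_R\kk\cong0$. If it were not acyclic, its top nonzero cohomology would be a finitely generated module $H$ with $H=H\m$, contradicting Nakayama's lemma. So $\PP$ vanishes on $\ker F$.
\end{proof}

\begin{lemma}\label{lem:compose}
Let $Q\colon\A\to\B$ be a localization. A functor $F\colon\B\to\mathcal C$ is a localization if and only if $FQ$ is.
\end{lemma}
\begin{proof}
Any $X\in\Perf\B$ is the image of an idempotent $e$ on some object $Q(Y)$. The cone of $1-e$ is $X\oplus X[1]$, and it lies in the essential image of $\Perf\A$. Hence $Q(\ker FQ)$ split-generates $\ker F$. Since $\ker Q\subset\ker FQ$, the quotients $(\Perf\A)/\ker FQ$ and $(\Perf\B)/\ker F$ agree up to summands.
\end{proof}

\subsection{A local algebra}
The following ring is a variant of Dubrovin's nearly simple chain domains, for which see \cite{BD}. We include a construction.

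\begin{lemma}\label{lem:ring}
There is a local algebra $R$ without zero divisors, containing elements $u\in1+\m$ and $0\ne x\in\m$ such that $uxu^{-1}=x^2$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the Baumslag--Solitar group with elements $u^ix^q$, for $i\in\Z$ and $q\in\Z[\frac12]$, and relations $ux^qu^{-1}=x^{2q}$. Its group algebra $\kk[\Gamma]$ is a skew Laurent polynomial ring over a commutative domain, so it is an Ore domain. The monomials with $q\ge0$ span a subalgebra $R_0$. Killing those with $q>0$ defines a homomorphism $\varepsilon\colon R_0\to\kk[u^{\pm1}]$.

We claim that $\Sigma=R_0\setminus\ker\varepsilon$ is a right Ore set. Given $a\in R_0$ and $\sigma\in\Sigma$, choose $a',\sigma'\in\kk[\Gamma]$ with $a\sigma'=\sigma a'$ and $\sigma'\ne0$. Multiply both on the right by a power of $x$ so that the smallest exponent $q$ appearing in either of them is zero. Then $a',\sigma'\in R_0$, and they do not both lie in $\ker\varepsilon$. If $\varepsilon(\sigma')=0$, then $\varepsilon(\sigma)\varepsilon(a')=0$, which forces $\varepsilon(a')=0$. Thus $\sigma'\in\Sigma$, as claimed.

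The localization $R_0\Sigma^{-1}$ is a domain containing $R_0$, and $\varepsilon$ extends to a map $R_0\Sigma^{-1}\to\kk(u)$. An element $a\sigma^{-1}$ with nonzero image has $a\in\Sigma$, so it is invertible. Let $R$ be the preimage of the ring of rational functions regular at $u=1$, and let $R\to\kk$ be evaluation there. This has the required properties.
\end{proof}

\subsection{The Viterbo map of a closed Lagrangian}
We use the sectorial Viterbo functor of \cite{Syl,GPS2}, and we do not distinguish domains from their completions. For Weinstein domains $\Min\subset M$, we need the following properties.
\begin{enumerate}
\item[(V1)] If $L\subset\Min$ is a compact brane, then $\hom(L,X)\cong\hom(\V L,\V X)$ for all $X$ \cite[Proposition 2.21]{Syl}.
\item[(V2)] If a brane $X$ is conical near $\partial\Min$ and has a primitive vanishing on $X\cap\partial\Min$, then $\V X\cong X\cap\Min$. This is the comparison in \cite[Section 2.6]{Syl} with the functor of \cite{AS}.
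\item[(V3)] If $M\setminus\Min$ is Weinstein, then $\V$ is a localization \cite[Proposition 11.2]{GPS2}.
\item[(V4)] Viterbo functors compose under nested inclusions \cite[Section 2]{HS}.
\end{enumerate}

Let $L\subset(M,\lambda)$ be a closed connected exact Lagrangian, with $\lambda|_L=df_L$. On a Weinstein neighborhood of $L$ we have $\lambda=\lambda_{\mathrm{can}}+dh$, where $h|_L=f_L$. After subtracting from $\lambda$ the differential of a cutoff of $h$, a small disk bundle $D^*L$ becomes a Liouville subdomain. Write $\V_L$ for its Viterbo functor. By deformation invariance, it is independent of the choices up to equivalence.

If $D$ is another connected exact Lagrangian, with primitive $f_D$, the \emph{action} of a point of $D\cap L$ is the value of $f_D-f_L$ there.

\begin{prop}\label{prop:criterion}
Let $L$ be a closed connected brane in a Weinstein domain $M$, and let $D$ be a connected brane meeting $L$ transversely in exactly two points, of equal action. Suppose $\hom(L,-)$ has a deformation $\PP$ over a local algebra $R$ such that the total cohomology of $\PP(D)$ is $R/xR$ for some $x\in\m$. Then $\V_L$ is not a localization.
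\end{prop}
\begin{proof}
Choose the Weinstein neighborhood so that it meets $D$ in two cotangent fibers. For the modified Liouville form, the primitive $f_D-h$ is constant on each fiber, with value the action of the intersection point. The two values agree, so (V2) applies. Since $L$ is connected, its cotangent fibers are isomorphic up to shift, and
\[
\V_L(D)\cong F[i]\oplus F[j]
\]
for a single fiber $F$.

By (V1), the functor $\hom(L,-)$ vanishes on $\ker\V_L$. If $\V_L$ is a localization, Lemma \ref{lem:nakayama} gives $\PP\cong\mathcal Q\circ\V_L$ for some $\mathcal Q$. Then $R/xR\cong H\oplus H$, where $H$ is the total cohomology of $\mathcal Q(F)$. This is impossible, because the underived tensor product $(R/xR)\otimes_R\kk$ is one-dimensional.
\end{proof}

\section{The Lagrangian}\label{sec:geometry}

\subsection{An immersed surface}\label{sec:surface}
We will build a closed surface $N$, a compact surface $U$ with boundary, and an immersion $\pi\colon U\to N$. Both surfaces are assembled from pieces, and we call the pieces of $U$ \emph{sheets}. Each sheet is a subset of a piece of $N$, and its \emph{edges} are the components of its frontier in that piece. Every edge is labeled \emph{closed} or \emph{open}. See Figure \ref{fig:pieces}.

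\begin{figure}
\begin{tikzpicture}[scale=.62]
\draw[gray] (-3,-3) rectangle (3,3);
\draw[thick] (-3,1)--(3,1) (-3,-1)--(3,-1) (1,-3)--(1,3);
\draw[thick,dashed] (-1,-3)--(-1,3);
\node at (-2,2) {$2$}; \node at (0,2) {$23$}; \node at (2,2) {$3$};
\node at (-2,0) {$12$}; \node at (0,0) {$123$}; \node at (2,0) {$13$};
\node at (-2,-2) {$2$}; \node at (0,-2) {$23$}; \node at (2,-2) {$3$};
\node at (0,-3.6) {$w$}; \node at (-3.6,0) {$s$};
\begin{scope}[xshift=5.5cm]
\fill[gray!50] (2,3)--(2.5,2.5)--(3,3)--cycle;
\fill[gray!50] (9,3)--(9.5,2.5)--(10,3)--cycle;
\fill[gray!50] (2,-3)--(2.5,-2.5)--(3,-3)--cycle;
\draw[gray] (0,-3) rectangle (12,3);
\draw[thick] (0,1)--(1,1)--(3,3) (9,3)--(11,1)--(12,1) (0,-1)--(1,-1)--(3,-3);
\draw[thick,dashed] (2,3)--(4,1)--(8,1)--(10,3) (2,-3)--(4,-1)--(12,-1);
\node at (6,0) {$\cl\op$}; \node at (6,2) {$\cl$}; \node at (8,-2) {$\cl$};
\node at (.8,2.2) {$\op$}; \node at (.8,-2.2) {$\op$}; \node at (11.2,2.2) {$\op$};
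\node at (6,-3.6) {$t$}; \node at (-.6,0) {$y$};
\end{scope}
\end{tikzpicture}
\caption{The joint $J$ and the band $B$ (not to scale). Closed edges are solid and open edges are dashed. Each region is labeled by the sheets over it. No sheet lies over the shaded regions.}\label{fig:pieces}
\end{figure}

The \emph{joint} is the square $J=[-3,3]^2$, with coordinates $(w,s)$ and three sheets
\[
U_1=\{|s|\le1\},\qquad U_2=\{w\le1\},\qquad U_3=\{w\ge-1\}.
\]
The edges of $U_1$ and $U_2$ are closed, and the edge of $U_3$ is open.

The \emph{band} is the square $B=[-3,3]^2$, with coordinates $(t,y)$. Choose smooth functions $f_\pm\colon[-3,3]\to[1,4]$ such that
\begin{itemize}
\item $f_+=1$ near $t=\pm3$, and $f_+=4$ on $[-2,2]$,
\item $f_-=1$ near $t=-3$, and $f_-=4$ on $[-2,3]$, and
\item each is monotone on $[-3,-2]$ and on $[2,3]$, with $f_\pm'\ne0$ wherever $1<f_\pm<4$.
\end{itemize}
The band has two sheets,
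\[
U_\cl=\{(t,y)\in B:-f_-(t)\le y\le f_+(t)\},\qquad
U_\op=\{(t,y)\in B:f_-(t)-5\le y\le5-f_+(t)\}.
\]
The edges of $U_\cl$ are closed and those of $U_\op$ are open. They cross transversely at the three places where $f_\pm=\frac52$.

Attach two copies $B_1,B_2$ of the band to $J$, and glue their sheets, along the following four \emph{seams}.
\begin{center}
\begin{tabular}{c|c|c|c|c}
end of band & side of $J$ & identification & $U_\cl$ joins & $U_\op$ joins\\ \hline
$B_1$, $t=-3$ & east, $w=3$ & $y=\pm s$ & $U_1$ & $U_3$\\
$B_1$, $t=3$ & south, $s=-3$ & $y=w$ & $U_2$ & $U_3$\\
$B_2$, $t=3$ & north, $s=3$ & $y=w$ & $U_2$ & $U_3$\\
$B_2$, $t=-3$ & west, $w=-3$ & $y=\pm s$ & $U_1$ & $U_2$
\end{tabular}
\end{center}
Choose the two signs so that $N_0=J\cup B_1\cup B_2$ is orientable, and smooth its corners. The sheets form a connected surface $U_0$ immersed in $N_0$, with $\chi(U_0)=\chi(N_0)=-1$.

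The edges join up, respecting their labels, into six embedded arcs which end transversely on $\partial N_0$. Four of these extend the lines in $J$. The other two are the upper open edges of the bands.

Let $N$ be the double of $N_0$, smoothed so that these arcs double to smooth circles, and let $U$ be the double of $U_0$ along the preimage of $\partial N_0$. We obtain an immersion $\pi\colon U\to N$. The surface $N$ has genus two. The surface $U$ is connected and orientable, with six boundary circles and $\chi(U)=-8$, so it too has genus two.

We call $\pi(\partial U)$ the \emph{front}. Coorient its closed components into $U$ and its open components out of $U$. The front has only transverse double points, so its conormal lift is an embedded Legendrian link $\Lambda\subset S^*N$.

\subsection{The generating function}
We fill $\Lambda$ by a multivalued version of the standard Lagrangians of \cite{NZ}. Let $r_\cl,r_\op\colon U\to[0,\infty)$ be defining functions for the closed and open parts of $\partial U$, respectively. Over $[-1,1]\times[-2,2]\subset B_2$, we take $r_\cl=1$ on both sheets, $r_\op=1$ on $U_\cl$, and $r_\op=1-y^2$ on $U_\op$. On the interior of $U$, set
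\[
G=\log r_\cl-\log r_\op+C\varphi,
\]
where $C>0$ is a constant and $\varphi\colon U\to\R$ is the smooth function we now describe. We write $\varphi_i$ and $G_i$ for the restrictions to a sheet $U_i$, viewed as functions on the corresponding subset of $N$, and put $\psi_{ij}=\varphi_i-\varphi_j$.

Choose $\kappa(w)$ with $\kappa=\frac12$ for $w\le1$, with $\kappa=0$ near $w=3$, and with $|\kappa'|<1$. Near the part of $J$ covered by at least two sheets, set
\[
\varphi_1=0,\qquad\varphi_2=10-w,\qquad\varphi_3=30-w-\kappa(w)s.
\]
On the three overlaps, this gives
\[
\psi_{13}=w+\kappa(w)s-30,\qquad\psi_{23}=\tfrac12s-20,\qquad\psi_{12}=w-10.
\]
Now travel east out of $J$, through $B_1$, north across $J$, through $B_2$, and back into $J$ from the west. Near each seam, the relevant $\psi_{ij}$ depends only on the coordinate in the direction of travel and increases in that direction. Its values at the four seams are, in order,
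\[
-27<-21.5<-18.5<-13.
\]
We can therefore extend $\varphi$ over the overlaps in both bands so that $\psi_{\cl\op}$ is a negative function of $t$ alone, with nowhere vanishing derivative. We take it to be affine on $[-2,2]$. Define $\varphi$ near the overlaps in the other half of $N$ by reflection. All the overlaps are disjoint from $\partial N_0$, and we extend $\varphi$ to the rest of $U$ arbitrarily.

\begin{lemma}\label{lem:embedded}
For $C$ sufficiently large, the exact Lagrangian immersion
\[
\operatorname{int}U\to T^*N,\qquad p\mapsto(\pi(p),dG_p)
\]
is a proper embedding.
\end{lemma}
\begin{proof}
It is proper because $|dG|\to\infty$ at $\partial U$. A double point is a critical point of $G_i-G_j$ on the overlap of two sheets, where $ij$ is one of $12$, $13$, $23$, or $\cl\op$. The two halves of $N$ are treated identically.

Suppose there are critical points $z_n$ for a sequence $C_n\to\infty$. Passing to a subsequence, we may assume they lie in a single overlap and converge to a point $z$ of its closure. Near $z$,
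\[
d(G_i-G_j)=C\,d\psi_{ij}+\sum_e\frac{\nu_e}{r_e}+O(1),
\]
where the error is independent of $C$. The sum is over the edges $e$ of the two sheets which pass through $z$, the function $r_e\ge0$ defines $e$, and $\nu_e=\pm dr_e$. The covector $\nu_e$ points into the overlap if $e$ is a closed edge of $U_i$ or an open edge of $U_j$. The only other case is the edge $w=1$ for $ij=12$, where it points out.

There are at most two such edges, and their conormals are independent. Dividing by $C_n$ and taking the limit, we find
\begin{equation}\label{eq:cone}
-d\psi_{ij}(z)=\sum_e\lambda_e\nu_e(z)\qquad\text{with }\lambda_e\ge0.
\end{equation}
If $ij$ is $12$ or $13$, each $\nu_e(z)$ is a positive multiple of $\pm ds$ or of $dw$, while $\partial_w\psi_{ij}>0$. If $ij=23$, each $\nu_e(z)$ is a multiple of $dw$, while $\partial_s\psi_{23}\ne0$. Both cases contradict \eqref{eq:cone}. If $ij=\cl\op$, the numbers $\nu_e(\partial_y)$ are nonzero and have the same sign, while $\partial_y\psi_{\cl\op}=0$. Then every $\lambda_e$ vanishes, contradicting $d\psi_{\cl\op}\ne0$.
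\end{proof}

Fix such a $C$ from now on.

\subsection{The test disk}
Choose a smooth even function $\eta(y)$ which vanishes on $[-1,1]$, has $\eta''>0$ elsewhere, and satisfies $\eta(2)=1$. Let
\[
O=\{t^2+\eta(y)<1\}\subset B_2.
\]
This is an open disk with smooth boundary. Its closure lies inside $U_\cl$, and its boundary is transverse to the edges $y=\pm1$ of $U_\op$. For $a>0$, define a function on $O$ by
\[
g_a=G_\cl-\log\bigl(1-t^2-\eta(y)\bigr)+ay.
\]

\begin{lemma}\label{lem:test}
For some $a>0$, the graph of $dg_a$ meets the graph of $dG$ transversely in exactly two points, and these have equal action.
\end{lemma}
\begin{proof}
The intersection points are the critical points of $g_a-G_\cl$ and of $g_a-G_\op$, and their actions are the critical values.

A critical point of $g_a-G_\cl$ satisfies $t=0$ and $\eta'/(1-\eta)=-a$. There is exactly one, and it is a nondegenerate minimum with $-2<y<-1$. Its value $m(a)$ satisfies $-2a\le m(a)\le-a$.

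The other function is defined for $|t|,|y|<1$, where it equals
\[
\bigl(C\psi_{\cl\op}(t)-\log(1-t^2)\bigr)+\bigl(ay+\log(1-y^2)\bigr).
\]
The first summand has positive second derivative and tends to $+\infty$ at $t=\pm1$. Its minimum value is some $m_0\le C\psi_{\cl\op}(0)<0$. The second has negative second derivative and tends to $-\infty$ at $y=\pm1$. Its maximum value $m_1(a)$ lies in $[0,a]$. So there is again exactly one critical point, it is nondegenerate, and its value is $m_0+m_1(a)$.

The difference $m_0+m_1(a)-m(a)$ is continuous in $a$ and lies between $m_0+a$ and $m_0+3a$. It therefore vanishes for some $a>0$.
\end{proof}

\subsection{Closing up}
We first make both graphs conical at infinity. Near a component of $\partial U$ there are collar coordinates $(\theta,r)$ in which $G=\pm\log r$. In the dual coordinates, the graph of $dG$ is
\[
\{\xi_\theta=0,\ \pm\xi_r>0,\ r=1/|\xi_r|\}.
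\]
Replace the last equation by $r=\beta(|\xi_r|/\Xi)/|\xi_r|$, where $\beta$ is a nonincreasing cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The result is an exact Lagrangian $L_U$ which agrees at infinity with the cone over $\Lambda$. The same procedure turns the graph in Lemma \ref{lem:test} into a Lagrangian disk $D$ which agrees at infinity with the outward conormal of $\partial O$.

The modifications take place at covectors of size at least comparable to $\Xi$, near the cones over disjoint embedded Legendrians. For large $\Xi$, they therefore create no self-intersections and no new points of $D\cap L_U$. Shrinking $D$ by the Liouville flow shows that it is isotopic to the \emph{conormal Lagrangian} of $O$, meaning a smoothing of the union of $O$ with its outward conormal.

Let $M$ be the result of attaching Weinstein $2$-handles to a large disk bundle in $T^*N$ along the six components of $\Lambda$. Domains of this form were studied in \cite{STW}. Let $K$ be the union of the six core disks, and set
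\[
L=L_U\cup K.
\]
This is a closed, oriented, embedded Lagrangian surface of genus two. It is exact because $H^1(L;\R)\to H^1(L_U;\R)$ is injective. The disk $D$ and the fibers $T^*_qN$ over points $q$ off the front avoid $\Lambda$ at infinity. They therefore define objects of both $\W(T^*N,\Lambda)$ and $\W(M)$.

Gradings and signs are determined by a polarization, which we choose as follows. The fiber polarization of $T^*N$ is transverse to $L_U$ except along its ends, where a small rotation in the $(r,\xi_r)$-plane makes it transverse. The space of Lagrangian complements to a Lagrangian plane is contractible. Hence the polarization extends over $K$, still transverse to $L$, and then over the handles.

This makes $L$ a brane. Its intersection points with the canonically graded fibers away from the ends all have the same degree, which we normalize to be zero. Put
\[
P=\hom_{\W(M)}(L,-).
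\]
Since $L$ is compact, $P$ is computed by ordinary Floer complexes and takes values in $\Perf\kk$. We have
\begin{equation}\label{eq:ranks}
P(T^*_qN)\cong\kk^{\#\pi^{-1}(q)}\ \text{ in degree zero},\qquad\dim H^\bullet P(D)=2.
\end{equation}
The differential vanishes for degree reasons in the first case and for action reasons in the second.

\section{Sheaves and regluing}\label{sec:sheaves}

\subsection{Functors as sheaves}
The front and $\partial O$ together form a system of curves with normal crossings. We may therefore choose an analytic structure on $N$ in which they are analytic. Let $\Sh_\Lambda(N)$ be the derived category of sheaves whose singular support at infinity lies in $\Lambda$. We use three results of Ganatra, Pardon, and Shende.
\begin{enumerate}
\item[(S1)] The category $\Perf\W(T^*N,\Lambda)^{\mathrm{op}}$ is equivalent to the category of compact objects of $\Sh_\Lambda(N)$. The fiber $T_q^*N$ corepresents the stalk at $q$. The conormal Lagrangian of the disk $O$ corepresents derived sections $\Gamma(O,-)$, up to shift \cite[Theorem 1.1 and Section 5]{GPS3}.
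\item[(S2)] This equivalence identifies the Orlov functor $\W(T^*\Lambda)\to\W(T^*N,\Lambda)$ with the left adjoint of microlocalization $\mu$ along $\Lambda$ \cite[Theorem 1.4 and the diagram following it]{GPS3}.
\item[(S3)] After passing to $\Perf$, the category $\W(M)$ is the homotopy pushout of
\[
\W(T^*N,\Lambda)\leftarrow\W(T^*\Lambda)\to\W(T^*K),
\]
where $T^*K$ is regarded as a sector \cite[Theorem 1.28]{GPS2}.
\end{enumerate}
Thus a functor from $\W(M)$ to complexes of $R$-modules amounts to three pieces of data: a sheaf $\G$ of $R$-modules in $\Sh_\Lambda(N)$, a functor on $\W(T^*K)$, and an isomorphism between $\mu\G$ and the restriction of that functor to $\W(T^*\Lambda)$. Its value on $D$ is $\Gamma(O,\G)$, up to shift.

We also recall the local description of $\Sh_\Lambda(N)$ from \cite[Section 3]{STZ}. An object is locally constant on each region of the complement of the front. Across each edge there is a map of stalks, directed against the coorientation. For us, it points out of the sheet at a closed edge and into the sheet at an open edge. At each crossing, the four maps form a commutative square with acyclic total complex. For stalks in degree zero, this \emph{crossing condition} says that the square identifies the kernels, and the cokernels, of parallel maps. The microlocalization is locally constant along $\Lambda$, with stalks the cones of the maps across the edges.

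For a sheet $U_i$, let $\kk_i$ be the constant sheaf on the complement of its open edges, extended by zero to the corresponding piece of $N$.

\subsection{The sheaf of $L$}
Let $\F\in\Sh_\Lambda(N)$ be the sheaf determined by $P$. By \eqref{eq:ranks}, its stalk on each region is a vector space whose dimension is the number of sheets, and $\Gamma(O,\F)\ne0$. These facts suffice to split $\F$ over $N_0$.

\begin{lemma}\label{lem:split}
There are decompositions
\[
\F|_J\cong\kk_1\oplus\kk_2\oplus\kk_3,\qquad\F|_{B_j}\cong\kk_\cl\oplus\kk_\op\quad(j=1,2)
\]
whose summands match along the seams in the same way as the sheets.
\end{lemma}
\begin{proof}
Consider a band, and let $V$ be the two-dimensional stalk on its central region. At each crossing, one of the four stalks vanishes. The crossing condition is then a short exact sequence
\[
0\to V_\cl\to V\to V_\op\to0,
\]
where $V_\cl$ and $V_\op$ are the stalks on the adjacent regions labeled $\cl$ and $\op$ in Figure \ref{fig:pieces}. There is one region labeled $\cl$ on each side of the band. The sheaf on the band is therefore determined by $V$ and two lines $\ell_+,\ell_-\subset V$. A region labeled $\cl$ carries the line belonging to its side, and a region labeled $\op$ carries the quotient by that line.

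Call the band \emph{split} if $\ell_+=\ell_-$. In that case, decomposing the sheaf into summands isomorphic to $\kk_\cl$ and $\kk_\op$ is the same as choosing a complement to this line. Such a choice can be made at either end of the band.

Covering $O$ by its intersections with $\{y>-1\}$ and $\{y<1\}$, we compute on $B_2$ that
\begin{equation}\label{eq:sections}
\Gamma(O,\F)\cong\bigl[\ell_+\oplus\ell_-\to V\bigr].
\end{equation}
This complex is not acyclic, so $B_2$ is split.

Now write $V_W\to V_C\to V_E$ for the stalks on the middle row of regions in $J$. They have dimensions $2$, $3$, and $2$. Because $B_2$ is split, the maps from $V_W$ to the regions above and below it are surjective with a common kernel $\ell_1$. By the crossing condition, $\ell_1$ injects into $V_C$ and $V_E$, and both the top and bottom rows are identified with
\[
V_W/\ell_1\to V_C/\ell_1\to V_E/\ell_1.
\]
Looking at the east seam, we conclude that $B_1$ is split. Looking at the north seam, where $B_2$ is attached, we conclude that the displayed row is a short exact sequence. Hence $V_W$ injects into $V_C$, and $V_C\to V_E$ is surjective. Its kernel is a line $\ell_2\subset V_W$ different from $\ell_1$.

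Any line $\ell_3\subset V_C$ not contained in $V_W$ now gives a decomposition of $\F|_J$, in which $\ell_i$ is the central stalk of $\kk_i$. It remains to choose $\ell_3$ so that this decomposition extends over both bands.

At the west seam, the complement to $\ell_1$ is $\ell_2$. Transport it through $B_2$ to the north seam. There it becomes a line $\Pi_1/\ell_1\subset V_C/\ell_1$, where $\Pi_1$ is a plane with $\Pi_1\cap V_W=\ell_1$. Take the same line at the south seam, and transport it through $B_1$ to the east seam. There it becomes a line $\Pi_2/\ell_2\subset V_C/\ell_2=V_E$, where $\Pi_2$ is a plane with $\Pi_2\cap V_W=\ell_2$. Then $\ell_3=\Pi_1\cap\Pi_2$ is a line not contained in $V_W$, and it induces the chosen complements at the north, south, and east seams.
\end{proof}

\subsection{Regluing along a figure eight}
Let $R$, $u$, and $x$ be as in Lemma \ref{lem:ring}. We will deform $\F$ by cutting it along walls and regluing by unipotent automorphisms. At the center of the joint we use the rule, familiar from spectral networks \cite{GMN}, that crossing walls of types $12$ and $23$ emit a wall of type $13$. Our surface is arranged so that the emitted wall comes back as \emph{both} of the walls which produced it.

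\begin{prop}\label{prop:deformation}
The functor $P$ has a deformation $\PP$ over $R$ such that the total cohomology of $\PP(D)$ is $R/xR$.
\end{prop}
\begin{proof}
Let $\mathcal R$ be the local system of free rank one $R$-modules on $N_0$ which is trivialized over $J\cup B_2$, and whose transport through $B_1$ from the south seam to the east seam is left multiplication by $u$. Extend it to $N$ by pulling back along the folding map $N\to N_0$. Since $u\in1+\m$, its reduction modulo $\m$ is the constant sheaf $\kk$. Each component of the front folds onto an arc. Hence $\mathcal R$ pulls back to a trivial local system on $\Lambda$, and we choose a trivialization lifting the given one modulo $\m$.

Let $\gamma\subset N_0$ be the figure eight formed by the two coordinate axes of $J$ and the lines $y=0$ in the bands. Using Lemma \ref{lem:split}, let $E_{ji}$ denote the map $\kk_i\to\kk_j$ which sends generator to generator, extended by zero on the other summands. The map $E_{21}$ is a morphism of sheaves near the whole horizontal axis, because the edge of $U_2$ is closed, and it vanishes for $w>1$. The map $E_{31}$ is defined near the eastern half of that axis, and $E_{32}$ is defined near the vertical axis.

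Given $x_1,x_2,x_3\in\m$, acting by left multiplication, we cut $\F\otimes_\kk\mathcal R$ along $\gamma$. Inside $J$, we reglue it by the automorphisms
\[
\begin{array}{ll}
1+x_1E_{21}&\text{when crossing the western half-axis northward},\\[2pt]
1+x_1E_{21}+x_3E_{31}&\text{when crossing the eastern half-axis northward},\\[2pt]
1+x_2E_{32}&\text{when crossing either vertical half-axis eastward}.
\end{array}
\]
The cocycle condition at the origin is
\[
(1+x_2E_{32})(1+x_1E_{21})=(1+x_1E_{21}+x_3E_{31})(1+x_2E_{32}),
\]
which is equivalent to
\begin{equation}\label{eq:joint}
x_3=x_2x_1.
\end{equation}

In each band we reglue by $1+n$, where $n$ is a locally constant map $\kk_\cl\otimes\mathcal R\to\kk_\op\otimes\mathcal R$ along the line $y=0$. At each seam, the automorphism chosen in $J$ already has this form. The values at the two ends of each band agree under parallel transport precisely when
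\begin{equation}\label{eq:bands}
x_3=c_1\,ux_2u^{-1}\qquad\text{and}\qquad x_1=c_2\,x_2.
\end{equation}
Here $c_1,c_2\in\kk^\times$ are constants which record the transport of the generators in Lemma \ref{lem:split} through $B_1$ and $B_2$, together with a sign if the crossing direction is reversed. Since $uxu^{-1}=x^2$, equations \eqref{eq:joint} and \eqref{eq:bands} are solved by
\[
x_1=c_1x,\qquad x_2=c_1c_2^{-1}x,\qquad x_3=c_1^2c_2^{-1}x^2.
\]

Let $\G$ be the reglued sheaf. It is locally isomorphic to $\F\otimes_\kk R$, so it lies in $\Sh_\Lambda(N)$ and its stalks are finitely generated free modules. All the regluing maps are the identity modulo $\m$, so $\G\otimes_R\kk=\F$.

Next we extend $\G$ over the handles. The front meets $\gamma$ at four points, all in $J$. At each of them, exactly one of the three summands has a nonzero microstalk. The regluing map has diagonal entries $1$, so it acts as the identity on that microstalk. The microstalks are concentrated in a single degree, so there are no higher homotopies to check, and we obtain an isomorphism
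\[
\mu\G\cong\mu(\F\otimes_\kk\mathcal R)\cong\mu\F\otimes_\kk R
\]
which reduces to the identity modulo $\m$. By (S2) and (S3), we can use it to glue $\G$ to $P|_{\W(T^*K)}\otimes_\kk R$. The result is a functor $\PP$ on $\W(M)$ with $\PP\otimes_R^{\mathbb L}\kk\cong P$.

The values of $\PP$ on $\W(T^*K)$ are perfect, because those of $P$ are. Its values on $\W(T^*N,\Lambda)$ are perfect, because the corepresentatives of stalks split-generate the compact objects of $\Sh_\Lambda(N)$. The images of these two categories split-generate $\W(M)$, so $\PP$ is a deformation of $P$.

Finally, the calculation \eqref{eq:sections} applies to $\G$. The two lines in $R^2$ now differ by the regluing map of $B_2$. In a suitable basis, they are spanned by $(1,0)$ and $(1,x)$. Thus $\Gamma(O,\G)$ is quasi-isomorphic to the two-term complex $R\xrightarrow{x}R$. Since $x\ne0$ and $R$ has no zero divisors, its total cohomology is $R/xR$.
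\end{proof}

\subsection{Non-localization and non-regularity}

\begin{proof}[Proof of Theorem \ref{thm:main}]
When $Z$ is a point, Lemma \ref{lem:test} and Proposition \ref{prop:deformation} verify the hypotheses of Proposition \ref{prop:criterion}. The construction of $M$ and $L$ did not depend on $\kk$.

In general, give $T^*Z$ its fiber polarization. The K\"unneth functor
\[
\W(M)\otimes\W(T^*Z)\to\W(M\times T^*Z)
\]
is fully faithful, and its image generates because it contains the cocores \cite{GPS2}. Therefore
\[
(X,Y)\mapsto\PP(X)\otimes_\kk\hom_{\W(T^*Z)}(Z,Y)
\]
defines a deformation of $\hom(L\times Z,-)$. Let $D'$ be the product of $D$ with a cotangent fiber of $Z$, made conical by a modification far from the compact Lagrangian $L\times Z$. Then $D'$ meets $L\times Z$ transversely in two points of equal action, and the value of the deformation on $D'$ has total cohomology $R/xR$. Proposition \ref{prop:criterion} applies again.
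\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:regular}]
If the cobordism were Weinstein, (V3) would contradict Theorem \ref{thm:main}. Suppose that $L\times Z$ were regular. By \cite[Lemma 2.2]{EGL}, after a Weinstein homotopy keeping it exact Lagrangian, the ambient domain would be obtained from $D^*(L\times Z)$ by attaching a Weinstein cobordism. By Moser's lemma, such a homotopy changes $\V_{L\times Z}$ only by equivalences. We again get a contradiction from (V3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
Pick a point $q\in N\setminus\pi(U)$, for instance in a shaded region of Figure \ref{fig:pieces}. Choose a Morse function on $N$ with one minimum, four saddles, and a single maximum at $q$. It presents $T^*N$ as a subcritical domain $X$, made of a ball and four $1$-handles, together with a $2$-handle whose cocore is $T^*_qN$. The complement of this cocore is the completion of $X$, and it contains $L_U$. We may therefore regard $L_U$ as a filling in $X$ of a link $\Lambda\subset\partial X$ disjoint from the attaching circle.

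Let $M_0$ be the result of attaching the six handles along $\Lambda$ to $X$. Then $L\subset M_0$, and $M$ is obtained from $M_0$ by attaching one more Weinstein handle. By (V3), (V4), and Lemma \ref{lem:compose}, the Viterbo functor of $L\subset M_0$ is not a localization.

Choose four disjoint Legendrian knots in $\partial X\setminus\Lambda$ such that the $i$th meets the belt sphere of the $i$th $1$-handle transversely in one point and misses the other belt spheres. The polarization of $X$ is orientable, so the obstruction to extending it over a handle attached along one of these knots is an even Maslov index. Stabilizing the knot changes this index by $\pm2$, so we can arrange that all four obstructions vanish.

Attaching handles along these knots cancels the $1$-handles. It produces a domain which is Weinstein deformation equivalent to the standard ball \cite{CE}. Identifying completions makes $L_U$ an exact filling, in the standard ball, of a six-component Legendrian link. It is connected and oriented of genus two, and its Maslov class vanishes because it is graded.

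Let $M_1$ be the result of attaching the same four handles to $M_0$. Equivalently, $M_1$ is the ball with six handles attached along $\partial L_U$. By (V3), (V4), and Lemma \ref{lem:compose} once more, the Viterbo functor of $L\subset M_1$ is not a localization. As in the proof of Corollary \ref{cor:regular}, it follows that $L$ is not regular in $M_1$.

If $L_U$ were regular in the ball, we could attach the six handles throughout the Weinstein homotopy. The final Liouville vector field would be tangent to $L_U\cup K=L$, making $L$ regular in $M_1$. Hence $L_U$ is not regular. It is not decomposable either, since decomposable cobordisms are regular \cite[Theorem 1.10]{CET}.
\end{proof}

\end{document}
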